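\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Sp}{\operatorname{Sp}}

\title{The ergodic hypothesis in complex time for polynomial Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that most polynomial Hamiltonians of large degree on $\C^{2n}$ satisfy the
ergodic hypothesis in complex time. With probability tending to one for the Kostlan
measure, and for all energies simultaneously, every non-constant complex trajectory is
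dense in its energy level and the Liouville measure is the only transverse invariant
measure. In particular every Borel first integral is almost everywhere a function of
the energy.
\end{abstract}
\maketitle

\section{Introduction}

A Hamiltonian system conserves its energy, and one may ask whether a typical system
conserves anything else. The ergodic hypothesis says that it does not, and the
quasi-ergodic hypothesis asks for a trajectory that is dense in its energy level. For
smooth real systems the invariant tori of KAM theory rule out generic ergodicity
\cite{MM}. A polynomial Hamiltonian, however, can also be integrated in complex time,
where the trajectories are Riemann surfaces. We show that in this setting both
hypotheses hold for most Hamiltonians of large degree.

Fix $n\ge2$. We write points of $\C^{2n}$ as $(p,q,z)\in\C\times\C\times\C^{2n-2}$ and
use the standard symplectic form $\sigma=dp\wedge dq+\sigma_0(z)$. A holomorphic
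function $f$ has the Hamiltonian vector field $X_f$ given by
\[
\dot p=-f_q,\qquad \dot q=f_p,\qquad \dot z=J\nabla_zf,
\]
where $J$ is the standard symplectic matrix. The non-constant complex trajectories in
$\{f=0\}$ will be called the \emph{leaves of $f$}. They foliate $\{f=0,\ df\neq0\}$,
and they do not change when $f$ is multiplied by a function without zeros. The
restriction of $\sigma$ to transversals is symplectic and is preserved by holonomy.
Hence $|\sigma^{n-1}|^2$ is a transverse invariant measure, the \emph{Liouville measure}.

\begin{defn}
A level set is \emph{minimal} if each of its leaves is dense in it, in the Euclidean
topology. It is \emph{uniquely ergodic} if every holonomy invariant transverse Radon
measure on its regular part is a multiple of the Liouville measure.
\end{defn}

Unique ergodicity implies ergodicity: a Borel union of leaves is null or conull. We
choose the Hamiltonian from the Kostlan ensemble,
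\[
H(x)=\sum_{|\alpha|\le d}\xi_\alpha
\Big(\frac{d!}{\alpha!\,(d-|\alpha|)!}\Big)^{1/2}x^\alpha ,
\]
where the $\xi_\alpha$ are independent standard complex Gaussians. Up to a scalar
factor, $H$ is distributed by the Fubini--Study volume of the Bombieri inner product.

\begin{thm}\label{main}
With probability tending to $1$ as $d\to\infty$, the following hold simultaneously for
all $h\in\C$.

\noindent (a) The level $\{H=h\}$ is minimal.

\noindent (b) The level $\{H=h\}$ is uniquely ergodic.
\end{thm}

Fubini's theorem then gives the ergodic hypothesis in its usual form.

\begin{cor}
With probability tending to $1$, every Borel function on $\C^{2n}$ that is constant on
the complex trajectories of $X_H$ agrees almost everywhere with a function of $H$.
\end{cor}

Large and small energies require different arguments. For large energies we obtain a
rate.

\begin{thm}\label{high}
Let $A>0$. For large $d$, with probability at least $1-d^{-A}$, all the levels
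$\{H=h\}$ with $|h|>3^d$ are minimal and uniquely ergodic.
\end{thm}

The remaining energies are governed by the zero set of the Gaussian entire function (GEF)
\[
G(w)=\sum_\alpha\xi_\alpha\frac{w^\alpha}{\sqrt{\alpha!}},\qquad w\in\C^{2n}.
\]

\begin{thm}\label{entire}
Let $\Lambda$ be an invertible linear map. Almost surely every connected component of
$\{G\circ\Lambda=0\}$ is minimal and uniquely ergodic.
\end{thm}

\begin{rem}
We do not prove that the conclusions of Theorem~\ref{main} hold almost surely in a fixed
degree, and we do not treat real coefficients.
\end{rem}

We know of no earlier result that gives a dense complex trajectory for a set of
polynomial Hamiltonians of positive measure when $n\geq 2$. The methods of Ziglin
\cite{Zi} and of Morales-Ruiz and Ramis \cite{MR} obstruct meromorphic first integrals.
Forn{\ae}ss and Sibony \cite{FS} studied boundedness and recurrence of orbits for
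Baire-generic holomorphic symplectic systems. For smooth ample hypersurfaces in
projective hyperk\"ahler manifolds, the foliation is not algebraic \cite{HV} and its
general leaf is Zariski dense \cite{Ab}; see \cite{AH} for a survey. Without the
symplectic constraint, density and ergodicity are known for generic polynomial vector
fields on $\C^2$ by work of Hudai-Verenov and Ilyashenko (see \cite{IY}), and for open
sets of foliations of projective space by work of Loray and Rebelo \cite{LR}. Those
proofs use contracting holonomy, which cannot occur inside an energy level.

We replace contraction by a renormalised form of the Solovay--Kitaev commutator
argument \cite{DN}. The use of commutators of analytic maps near the identity goes back
to Ghys \cite{Gh} and is central in \cite{LR}. Different criteria for the stable
ergodicity or transitivity of conservative group actions appear in \cite{DK,Zh}.
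Producing a stable local structure with positive probability in a Gaussian field is the
barrier method of \cite{NS}; it was applied to real Hamiltonians in \cite{EPR}.

Section~2 introduces a local structure, called a trap, which forces minimality and
unique ergodicity once every leaf meets one. Section~3 shows that leaves are rarely
tangent to a hyperplane to high order. Theorems~\ref{high}, \ref{entire} and \ref{main}
are proved in Sections~4, 5 and 6 respectively.

We write $B_r=B(0,r)$, and $\zeta'=(q,z)$ when $\zeta=(p,q,z)$. Throughout, $k=2n$, and
$c,C$ are positive constants that may change from line to line. The group $\Sp(n)$ of
unitary symplectic maps acts transitively on the unit sphere. An event is
\emph{overwhelming} if it fails with probability $O(d^{-A})$ for every $A$. A lower bound
for the probability of a statement refers to a measurable event on which it holds.

\section{Leaves, Traps and Gaussian Functions}

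\subsection{The maximum principle}
Where the zero set of $f$ is a graph $p=P(q,z)$ with $f_p\ne0$, the leaves are the
solutions of
\begin{equation}\label{graph}
\frac{dz}{dq}=-J\nabla_zP(q,z).
\end{equation}
An \emph{invariant set} is the closure, in the domain of $f$, of a union of leaves. It
is preserved by the local flow of $X_f$.

\begin{lemma}\label{maxp}
Let $Z$ be an invariant set, $D$ a compact subset of the domain of $f$, and $v$ a
plurisubharmonic function with $e^v$ continuous. Then $v\le\max_{Z\cap\partial D}v$ on
$Z\cap D$.
\end{lemma}
\begin{proof}
For $\kappa>0$ the function $v+\kappa|\zeta|^2+\kappa\log|X_f|$ equals $-\infty$ at the
zeros of $X_f$ and has no finite local maximum on a leaf. So its maximum over $Z\cap D$
is attained on $\partial D$. Letting $\kappa\to0$ proves the inequality where
$X_f\neq0$, and such points are dense in $Z$.
\end{proof}

\begin{lemma}\label{contact}
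Let $r\ge100$ and let $Z\ni0$ be an invariant set in $B_2$ on which $\re p\le1/r$. For
each $s\in(0,1]$ there is a point of $Z$ with
\[
|\zeta'|=s,\qquad \re p\ge-4/r,\qquad |p|\le3r^{-1/4}.
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{maxp} to $D=\{|p|\le1,|\zeta'|\le s\}$ and
$v=\re p+r^{-1/2}\re p^2+|\zeta|^2/r$. We get a point of $Z\cap\partial D$ at which
$p=a+ib$ satisfies $a+r^{-1/2}(a^2-b^2)\ge-2/r$. Since $-1\le a\le1/r$, this forces
$a\ge-4/r$ and $b^2\le4r^{-1/2}$. Hence $|p|\le 3r^{-1/4}<1$, and so $|\zeta'|=s$.
\end{proof}

\subsection{Traps}\label{traps}
Let $\mathfrak g$ be the Lie algebra of affine Hamiltonian vector fields $\xi(z)=Az+b$
on $\C^{2n-2}$, with norm $\max(\|A\|,|b|)$. It satisfies
$[\mathfrak g,\mathfrak g]=\mathfrak g$. Put $\delta=1/100$. A small constant
$\varepsilon=\varepsilon(n)$ will be fixed in the next lemma.

\begin{defn}
A pseudogroup $\G$ of local holomorphic symplectic maps of $\C^{2n-2}$ is \emph{rich at
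$(a,\rho)$} if for each $\xi\in\mathfrak g$ with $\|\xi\|\le\delta$ there is $g\in\G$,
defined on $\overline{B(a,\rho)}$, such that
\[
|g(a+\rho z)-a-\rho\exp\xi(z)|<\varepsilon\rho\qquad\text{for }|z|\le1.
\]
\end{defn}

\begin{lemma}\label{SK}
There are $\varepsilon,\theta\in(0,1/100]$, depending only on $n$, with the following
property. If $\G$ is rich at $(a,\rho)$, then for all $x,y\in B(a,\delta\rho/2)$ and
$j\ge1$ some $g\in\G$ differs from the translation by $y-x$ by less than
$\varepsilon\theta^j\rho$ on $\overline{B(x,\theta^j\rho)}$.
\end{lemma}
\begin{proof}
We may take $(a,\rho)=(0,1)$. We first prove a correction statement.

$(*)$ \emph{Let $g$ be holomorphic and symplectic, with $|g-\exp\xi|\le\varepsilon$ on
$\overline{B_1}$ and $\|\xi\|\le\delta$, and let $|z_0|\le1/4$. Then some $\gamma\in\G$
satisfies $|\gamma\circ g-\exp\xi|<\theta\varepsilon$ on $\overline{B(z_0,\theta)}$.}

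Let $T$ be the affine symplectic map with the same $1$-jet as $g$ at $z_0$. By Cauchy's
estimates $|g-T|\le C\varepsilon|z-z_0|^2$ on $B(z_0,1/4)$, and
$\exp\xi\circ T^{-1}=\exp\eta$ with $\|\eta\|\le C\varepsilon$. Using a basis of
$\mathfrak g$ made of brackets, write $\eta=\sum_i[\alpha_i,\beta_i]$ with
$\|\alpha_i\|,\|\beta_i\|\le C\sqrt\varepsilon$. Richness gives maps in $\G$ of the form
$\id+\alpha_i+O(\varepsilon)$ and $\id+\beta_i+O(\varepsilon)$.

If $u,v$ are holomorphic and $O(s)$ on $B_1$, Taylor's formula shows that the commutator
of $\id+u$ and $\id+v$ is $\id+[u,v]+O(s^3)$ on $B_{7/8}$, where $[u,v]=Du\,v-Dv\,u$.
So the product $\gamma$ of the commutators of our maps equals
$\exp\eta+O(\varepsilon^{3/2})$ on $B_{3/4}$. Therefore
\[
|\gamma\circ g-\exp\xi|\le C(\varepsilon^{3/2}+\varepsilon\theta^2)
\qquad\text{on }\overline{B(z_0,\theta)}.
\]
Choosing first $\theta$ and then $\varepsilon$ small proves $(*)$.

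If $Az+b$ has norm at most $\delta$, so does $A(z-z_0)+\theta b$. Applying $(*)$ to the
latter field shows that $\G$ is rich at $(z_0,\theta)$. By induction it is rich at
$(y,\theta^j)$ for every $j\ge1$. The case $j=1$ of the lemma is $(*)$ with $\xi=y-x$
and $z_0=x$. To pass from $j$ to $j+1$, identify both $B(x,\theta^j)$ and
$B(y,\theta^j)$ with $B_1$, and apply $(*)$ with $\xi=0$ and $z_0=0$.
\end{proof}

\begin{defn}
Work in any affine coordinates in which $\sigma$ is a constant multiple of the standard
form. A \emph{trap} for $f$ is a transversal $\{q=q_0,\ p=P(z)\}\subset\{f=0,\ f_p\ne0\}$
whose holonomy pseudogroup, written in the coordinate $z$, is rich at some $(a,\rho)$.
Its \emph{core} is the part over $B(a,\delta\rho/2)$. A leaf that meets a core, and each
point of such a leaf, is \emph{trapped}.
\end{defn}

The trapped points form an open subset of $\{f=0\}$. By compactness, richness is
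witnessed by finitely many holonomy maps, and holonomy along a compact family of paths
depends continuously on $f$. This gives the following \emph{stability property}: if all
zeros of $f$ in a compact set $D$ are trapped, the same holds for every holomorphic
function close enough to $f$ on a suitable bounded open set.

\begin{prop}\label{criterion}
If all points of a connected component $Y$ of $\{f=0,\ df\ne0\}$ are trapped, then $Y$
is minimal and uniquely ergodic.
\end{prop}
\begin{proof}
By Lemma~\ref{SK} a leaf that meets a core $U$ is dense in $U$. Its closure therefore
contains the union of all leaves meeting $U$, which is an open neighbourhood of the
leaf. It follows that every closed union of leaves is open in $Y$. So $Y$ is minimal.

Let $\nu$ be an invariant Radon measure on $U$ and put $\rho_j=\theta^j\rho$. The map
given by Lemma~\ref{SK} sends $B(x,\rho_j/2)$ injectively into $B(y,\rho_j)$, so
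\[
\nu(B(x,\rho_j/2))\le\nu(B(y,\rho_j))
\]
for all $x,y\in U$ and large $j$. Thus the upper density of $\nu$ at every $x$ is at
most $C$ times its Lebesgue derivative at almost every $y$. Hence $\nu$ has a density
$\phi$, and $\operatorname{ess\,sup}\phi\le C\operatorname{ess\,inf}\phi$. The same
applies to the invariant measure with density $\phi-\operatorname{ess\,inf}\phi$, so
$\phi$ is constant. Since every leaf meets $U$, a transverse invariant measure is
determined by its restriction to $U$.
\end{proof}

The top degree part of $H$ is almost surely irreducible. Then every $H-h$ is
irreducible, so the regular part of each level is connected and dense in that level.
To prove our theorems it therefore suffices to show that the leaves concerned are
trapped.

\subsection{Gaussian estimates}
We use the following standard facts; see \cite[Chapter 2]{HKPV} for the first two in
one variable.
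\begin{itemize}
\item[(G1)] A centred Gaussian holomorphic function with variance at most $1$ on a ball
exceeds $s$ in modulus somewhere on a given smaller concentric ball with probability at
most $Ce^{-cs^2}$.
\item[(G2)] The translates $G_a(w)=G(a+w)e^{-\langle w,a\rangle-|a|^2/2}$ have the law
of $G$. Their covariance with $G$ tends to $0$ as $a\to\infty$, so translation is mixing
and invariant events have probability $0$ or $1$.
\item[(G3)] (Cameron--Martin) Adding to $G$ an element of the Fock space, which has
reproducing kernel $e^{\langle w,w'\rangle}$, gives an equivalent law.
\item[(G4)] (Bulinskaya) Almost surely $G$ and $dG$ have no common zero.
\item[(G5)] (\cite{ST}; see \cite{BMO} for general weights) A GEF of one variable has no
zero in a given disc of radius $R\geq1$ with probability at most $e^{-cR^4}$.
\end{itemize}
Define the \emph{normalised energy} $E(x)=|H(x)|(1+|x|^2)^{-d/2}$. The homogenisation
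$\widehat H$ of $H$ has a unitarily invariant law. By (G1), applied on polynomially many
projective balls of radius $d^{-1/2}$, the event
\begin{equation}\label{sup}
\sup E\le\log d
\end{equation}
is overwhelming. We assume from now on that it holds.

A point $a$ with $|a|=t\ge1$ can be written $a=tUe$, where $U\in\Sp(n)$ and $e=(1,0,0)$.
Put $u=1/t$ and $N=1+u^2$. The \emph{chart at $a$} is $x(\zeta)=tU(e+\zeta/\sqrt d)$.
It is a similarity and multiplies $\sigma$ by a constant. Define $f=f_{u,U}$ by
\begin{equation}\label{chart}
H(x(\zeta))=(1+t^2)^{d/2}\Big(1+\frac{p}{N\sqrt d}\Big)^df(\zeta).
\end{equation}
Put $\Lambda_u\zeta=(up/N,\zeta'/\sqrt N)$. Whenever a linear map $\Lambda$ is under
discussion we write $W(\zeta)=e^{|\Lambda\zeta|^2/2}$.

\begin{lemma}\label{coupling}
For each $(u,U)$ there is a GEF $G$, on an enlarged probability space, such that the
following is overwhelming, uniformly in $(u,U)$. With $\Lambda=\Lambda_u$, every chart
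whose parameters are within $d^{-2}$ of $(u,U)$ satisfies, on $B_{3\log d}$,
\[
|f-G\circ\Lambda|\le d^{-1/3}W,\qquad C^{-1}|f|/W\le E(x(\zeta))\le C|f|/W .
\]
\end{lemma}
\begin{proof}
We have $f(\zeta)=\widehat H(u,U(e+\zeta/\sqrt d))\,N^{d/2}(N+p/\sqrt d)^{-d}$. A unitary
change of the first two coordinates takes $(u,1+p/\sqrt d)$ to
$N^{-1/2}(N+p/\sqrt d,\ up/\sqrt d)$. By unitary invariance, $f(\zeta)=F(w)$, where
\[
w=\frac{\Lambda\zeta}{1+p/(N\sqrt d)},\qquad
F(w)=\sum_{|\alpha|\le d}\xi'_\alpha
\Big(\frac{d!}{(d-|\alpha|)!\,d^{|\alpha|}}\Big)^{1/2}\frac{w^\alpha}{\sqrt{\alpha!}},
\]
and the $\xi'_\alpha$ are independent standard Gaussians. Moreover
$E=|F(w)|(1+|w|^2/d)^{-d/2}$, which gives the second estimate.

Define $G$ using the $\xi'_\alpha$ and further independent coefficients. The variance of
$F(w)-G(w)$ is at most $Cd^{-2}(1+|w|)^8e^{|w|^2}$, and
$|w-\Lambda\zeta|\le d^{-1/2+o(1)}$. So (G1), \eqref{sup} and Cauchy's estimates give
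$|f-G\circ\Lambda|\le d^{-1/2+o(1)}W$. Finally, by \eqref{sup}, the derivatives of $f$
with respect to $u$ and $U$ are $O(Wd\log d)$.
\end{proof}

Thus polynomially many GEFs describe all the charts. Note that $\Lambda_u$ degenerates
in the radial direction $p$ as $a\to\infty$.

\section{Degenerate Points}

For $g=G\circ\Lambda$ put
\[
\Phi=\frac{|g|}{W}+\sum_{j=1}^k\frac{|X_g^jp|}{W^j}.
\]
This is small where the trajectory is close to the zero set and has high contact with a
hyperplane $p=\mathrm{const}$. We show that such points form boundedly many small
clusters. As in \cite{SZZ,BMO}, the estimate comes from a lower bound for a covariance
matrix at separated points.

\begin{lemma}\label{points}
Let $A>0$, $0<\beta<1$ and $K\ge1$. There is an integer $m$ such that the following holds
for large $r$. Suppose that $\|\Lambda\|\le K$ and that $|\Lambda v|\ge|v|/K$ whenever
$p(v)=0$. Then, with probability at least $1-r^{-A}$, there are no points
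$\zeta_1,\dots,\zeta_m\in B_{3\log r}$ with
\[
\Phi(\zeta_i)\le r^{-\beta},\qquad
|\Lambda(\zeta_i-\zeta_j)|\ge e^{-\sqrt{\log r}}\quad(i\ne j).
\]
\end{lemma}
\begin{proof}
Let $T(w)=(T_0,\dots,T_k)$, where $T_j=e^{-|w|^2/2}D^jG(w)$. By (G1) and (G2) we may
assume that $T$ and its Lipschitz constant are at most $r^{o(1)}$ on the ellipsoid
$\mathcal E=\Lambda B_{3\log r}$.

Fix points $w_1,\dots,w_m\in\mathcal E$ with mutual distances at least
$\frac12e^{-\sqrt{\log r}}$. We claim that $(T(w_i))_i$ has density at most $r^{o(1)}$.
Indeed, a normalised jet of size one at $w_i$, together with zero jets at the other
points, is realised by a function $e^{\langle w,w_i\rangle-|w_i|^2/2}\pi(w-w_i)$. By
Hermite interpolation $\pi$ can be taken to be a polynomial of bounded degree with
coefficients at most $r^{o(1)}$, and then the function has Fock norm at most $r^{o(1)}$.
So the covariance matrix is at least $r^{-o(1)}$.

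The vector $v=X_g/W$ is a linear function of $T_1$, with $|v|=|T_1\circ\Lambda|$. The
quantity $P_j=W^{-j}X_g^jp$ is a polynomial in $T$ with bounded coefficients, and by
induction
\begin{equation}\label{triangular}
P_j=-T_j[\Lambda\partial_q,\Lambda v,\dots,\Lambda v]
+(\text{a polynomial in }T_1,\dots,T_{j-1}).
\end{equation}
As a function of $T_j$, its gradient has norm at least $c|\Lambda v|^{j-1}$. Put
$s=r^{-\beta}$ and $\eta=s^{1/k^2}$. A point $\zeta$ with $\Phi(\zeta)\le s$ is of one of
two types.

1. Suppose $|\Lambda v|\ge\eta$. Move $\Lambda\zeta$ to an $s$-net of $\mathcal E$, which
has at most $r^{o(1)}s^{-2k}$ points. At the new point $T$ lies in the set
\[
|T|\le r^{o(1)},\qquad |T_0|+\sum_j|P_j|\le r^{o(1)}s,\qquad |\Lambda v|\ge\eta/2 .
\]
Integrating over $T_k,T_{k-1},\dots,T_0$ in turn and using \eqref{triangular}, we see
that this set has volume at most $r^{o(1)}s^{2k+2}\eta^{-k(k-1)}$. The volume times the
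size of the net is at most $r^{o(1)}s$.

2. Suppose $|\Lambda v|<\eta$. Since $|p(v)|=|P_1|\le s$, we have $|v|\le C\eta$. Let
$s_0$ be the least singular value of $\Lambda$; the others are at least $1/K$. Move
$\Lambda\zeta$ to an $\eta$-net of $\mathcal E$, which has at most
$r^{o(1)}\eta^{2-2k}\max(1,s_0/\eta)^2$ points. At the new point $|T|\le r^{o(1)}$ and
$|T_0|+|T_1\circ\Lambda|\le r^{o(1)}\eta$. This set has volume at most
$r^{o(1)}\eta^{2k}\min(1,\eta/s_0)^2$, so the product is now at most $r^{o(1)}\eta^2$.

The moved points remain $\frac12e^{-\sqrt{\log r}}$-separated. A union bound gives
probability at most $r^{o(1)}\eta^m$, and we take $m$ large.
\end{proof}

Call a holomorphic function on $B_5$ \emph{$r$-flat} if it has an invariant set $Z$, a
point $x\in Z\cap\overline{B_1}$ and a linear form $\ell$ of norm one such that
$\re\ell(\zeta-x)\le1/r$ on $Z\cap B_4$. We say that an open ball \emph{touches} $Z$ at
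$x\in Z$ if it misses $Z$ and has $x$ on its boundary. If a ball of radius $r$ touches
$Z$ at $x\in\overline{B_1}$, then $\re\ell(\zeta-x)\le|\zeta-x|^2/2r$ on $Z$ for some
$\ell$, so the function is $(r/13)$-flat.

\begin{cor}\label{flat}
Let $A>0$ and $\|\Lambda\|,\|\Lambda^{-1}\|\le K$. Outside an event of probability at
most $C_{A,K}r^{-A}$, no holomorphic function within $r^{-1/2}$ of $G\circ\Lambda$ on
$B_5$ is $r$-flat.
\end{cor}
\begin{proof}
Let $f$ be such a function. After replacing $1/r$ by $6/r$ we may take $\ell$ from a
fixed set of $O(r^{4n})$ forms. Treating each form separately and rotating by $\Sp(n)$,
we assume $\ell=p$. By (G1) we may also assume $|f|\le r^{o(1)}$.

Lemma~\ref{contact} gives points $\zeta_i\in Z$, $1\le i\le m$, with
$|\zeta_i'-x'|=i/m$ and $\re p(\zeta_i-x)\ge-24/r$. The trajectory $\gamma$ of $X_f$
through $\zeta_i$ stays in $Z\cap B_4$ for complex times $|\tau|\le r^{-o(1)}$, and
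there $\re p(\gamma(\tau)-\zeta_i)\le30/r$. The Borel--Carath\'eodory inequality gives
$|X_f^jp(\zeta_i)|\le r^{-1+o(1)}$ for $j\le k$. Hence $\Phi(\zeta_i)\le r^{-1/3}$, and
Lemma~\ref{points} applies.
\end{proof}

\section{Proof of Theorem~\ref{high}}

The proof rests on two propositions. The first says that a typical point of phase space
is trapped. The second brings leaves to such points.

\begin{prop}\label{wall}
For each $A$ there is $\beta\in(0,1/100)$ such that, for large $d$ and with probability
at least $1-d^{-A}$, every $x$ with $|x|\ge1$ and $E(x)\ge d^{-\beta}$ is trapped in its
energy level.
\end{prop}

\begin{prop}\label{entry}
Let $A>0$ and $0<\beta<1/100$. For large $d$ and with probability at least $1-d^{-A}$,
the closure of every leaf that misses $B_2$, of any energy, contains a point with
$E\ge d^{-\beta}$.
\end{prop}

Since the trapped points are open in their level, the two propositions show that every
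leaf missing $B_2$ is trapped. By \eqref{sup}, a leaf meeting $B_2$ has energy at most
$5^{d/2}\log d\le3^d$ in modulus. So Theorem~\ref{high} follows from
Proposition~\ref{criterion}.

In both proofs we use polynomially many GEFs from Lemma~\ref{coupling}. After increasing
$A$, it is enough to treat the charts described by one of them.

\begin{proof}[Proof of Proposition~\ref{wall}]
Use the chart at $x$, so that $|f(0)|=E(x)$. Put
\[
R=(\log d)^{1/3},\qquad Q=d^\beta,\qquad\eta=d^{-1/100},\qquad\mu=N/\sqrt d .
\]
We shall choose an integer $m=m(n,A)$ first and $\beta$ afterwards. Exponents $C$ in
$Q^C$ depend only on $n$ and $m$, so we may assume that all such powers are at most
$\eta^{-1/2}$. On $B_{5R}$ we have $W=d^{o(1)}$. Expand
\[
g(q,z):=G(\Lambda(0,q,z))=\sum_\alpha c_\alpha g_\alpha(q)z^\alpha .
\]
Up to a dilation of $q$ by a factor in $[2^{-1/2},1]$, the $g_\alpha$ are independent
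GEFs of one variable. Also $c_0=1$, and $c\le c_\alpha\le1$ for $|\alpha|\le2$.

\smallskip
1. \emph{Contours.} Divide $[0,R]$ into $2m+3$ equal intervals, numbered from $0$. By
(G5) and (G1) the following is overwhelming: $g_0$ has zeros $a_0,\dots,a_{m+1}$ with
$|a_i|$ interior to interval number $2i$, and
\begin{equation}\label{growth}
|g_0(q)|\le(1+|q|)^{1/2}\,W(0,q,0)\log d\qquad(q\in\C).
\end{equation}
Condition on such a $g_0$ with $|g_0(0)|\ge1/2Q$. By Jensen's formula $g_0$ has
$\nu\le C\log Q$ zeros $a$ in $|q|\le2R$. Write
\[
g_0(q)=g_0(0)\,\omega(q)\prod_a(1-q/a).
\]
The maximum principle on $|q|\le4R$ gives $|\omega|\le Q^2$. Harnack's inequality then
gives $|\omega|\ge Q^{-4}$ on $|q|\le R$. Moreover
\[
|1-q/a|\ge|\sin(\arg q-\arg a)|,\qquad |1-q/a|\ge\big||q|-|a|\big|/2R .
\]
Averaging the logarithms over directions and over radii, we find a radius of the disc
$|q|\le R$, and circles $C_0,\dots,C_m$ centred at $0$, on which the product is at least
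$(c/m)^\nu$. Here the radius of $C_j$ lies in interval number $2j+1$. On all these curves
$|g_0|\ge Q^{-C}$. We choose them measurably in terms of $g_0$.

Let $\nu_j\ge1$ be the number of zeros inside $C_j$. Using the chosen radius to reach the
circles, form the loop $\Gamma_j=\nu_0C_j-\nu_jC_0$ based at $0$, for $1\le j\le m$. The
function $\log g_0$ returns to its initial value along $\Gamma_j$. Therefore
\[
I_j(z)=\int_{\Gamma_j}\log\frac{g(q,z)}{g_0(0)}\,dq
\]
is holomorphic for $|z|\le Q^{-C}$, and its derivatives of order at most three are
bounded there by $Q^C$.

\smallskip
2. \emph{The integrals span.} Let $\mathcal P$ be the real vector space of complex
polynomials in $z$ of degree at most two without constant term, let $D=\dim\mathcal P$,
and let $I_j^{(2)}\in\mathcal P$ be the Taylor polynomial of $I_j-I_j(0)$. Put
$L_j(\phi)=\int_{\Gamma_j}\phi/g_0\,dq$. The coefficient of $z^\alpha$ in $I_j^{(2)}$ is
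$c_\alpha L_j(g_\alpha)$, plus a term involving only the $g_{\alpha'}$ with
$|\alpha'|<|\alpha|$. The entire functions
\[
\phi_i(q)=g_0(q)\Big(\frac1{q-a_i}-\frac1{q-a_{i+1}}\Big),\qquad1\le i\le m,
\]
have Fock norm at most $d^{o(1)}$ by \eqref{growth}. Also $L_j(\phi_i)=0$ for $j\ne i$,
while $|L_i(\phi_i)|=2\pi\nu_0$. So the covariance matrix of $(L_j(g_\alpha))_j$ is at
least $d^{-o(1)}$, and $(I_j^{(2)})_j$ has conditional density at most $d^{o(1)}$.

For a fixed real linear form $\ell$ of norm one, the probability that
$\|I_j^{(2)}\|\le Q^C$ and $|\ell(I_j^{(2)})|\le2\eta$ for all $j$ is thus at most
$d^{o(1)}(Q^C\eta)^m$. Summing over an $\eta Q^{-C}$-net of forms gives at most
$d^{o(1)}\eta^{m/2-2D}$. We fix $m$ so that this is $o(d^{-A})$. Outside this event,
$\max_j|\ell(I_j^{(2)})|\ge\eta$ for every $\ell$ of norm one. By duality, every
$P\in\mathcal P$ can be written as
\begin{equation}\label{span}
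P=\sum_jt_jI_j^{(2)},\qquad t_j\in\mathbb R,\quad\sum_j|t_j|\le\|P\|/\eta .
\end{equation}

\smallskip
3. \emph{Holonomy.} By \eqref{chart}, the energy level of $x$ contains the solutions of
\[
d\log\Big(1+\frac p{N\sqrt d}\Big)=-\log\frac{f(p,q,z)}{f(0)} .
\]
Continue the right side along $\Gamma_j$, for $|p|,|z|\le Q^{-C}$. It is bounded by
$Q^C$ and returns to its initial branch. By Rouch\'e's theorem the equation has a unique
solution $p$ in this range, and
\[
p=-\mu\log\frac{g(q,z)}{g_0(0)}+O(\mu Q^Cd^{-1/3}).
\]
Integrating \eqref{graph} along $\Gamma_j$, we obtain holonomy maps of the transversal
$\{q=0\}$ through $x$ of the form
\[
\gamma_j(z)=z+\mu J\nabla I_j(z)+O(\mu d^{-1/4}),\qquad|z|\le Q^{-C}.
\]

Put $\rho=d^{-1/10}$ and $S=\lceil d^{1/5}\rceil$. Given $\|\xi\|\le\delta$, choose
$P\in\mathcal P$ with $J\nabla P(z)=\rho\,\xi(z/\rho)$. Then $\|P\|\le C$. Take $t_j$
from \eqref{span} and let $n_j$ be an integer nearest to $t_j/\mu S$. On $B_{2\rho}$ the
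map $\gamma=\gamma_1^{n_1}\circ\dots\circ\gamma_m^{n_m}$ satisfies
\[
\Big|\gamma(z)-z-\frac{J\nabla P(z)}S\Big|
\le\frac{Q^C}S\Big(\mu S+\frac{d^{-1/4}}\eta+\frac1{\eta^2S}+\frac{\rho^2}\eta\Big)
=\frac{o(\rho)}S .
\]
The four terms come from rounding the $n_j$, from the error in $\gamma_j$, from the
displacement during the composition, and from the cubic terms of the $I_j$. Since
$J\nabla P$ has Lipschitz constant at most $\delta$, the iterate $\gamma^S$ is within
$o(\rho)$ of its time-one flow on $\overline{B_\rho}$. So the holonomy is rich at
$(0,\rho)$, and $x$ lies in the core of a trap.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{entry}]
Let $Z$ be the closure of the leaf. Use the chart at a point of $Z$ nearest to the
origin; its norm is $t\ge2$. On $Z$ we have
\[
\psi(\zeta):=d\big(|x(\zeta)|^2/t^2-1\big)=2\sqrt d\,\re p+|\zeta|^2\ge0 .
\]
Put $R=\log d$ and $\lambda=d^{-\beta/7k}$. Apply Lemma~\ref{points} with $r=d$ and take
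a maximal separated family. This gives fewer than $m$ points $y_i\in\C^{2n-1}$, with
$|y_i|\le2R$, such that every $\zeta\in B_{2R}$ with $\Phi(\zeta)\le\lambda$ satisfies
$|\zeta'-y_i|\le2e^{-\sqrt R}$ for some $i$.

\smallskip
1. \emph{A non-degenerate point.} Consider
\[
D=\{|p|\le1,\ |\zeta'|\le R,\ \psi\le10R\},\qquad
v=2\sqrt d\,\re p+R^2\re p^2+R\sum_i\log|\zeta'-y_i| .
\]
Choose $s\in(0,1]$ at distance at least $1/2m$ from all the $|y_i|$.
Lemma~\ref{contact}, applied to $-p$ with $r=\sqrt d/2$, gives a point of $Z\cap D$ at
which $v\ge-CR$. On $Z\cap D$ we have $|\re p|\le R^2/\sqrt d$, and hence
\[
v\le10R+1-|\zeta'|^2-R^2(\im p)^2+R\sum_i\log|\zeta'-y_i| .
\]
This is less than $-R^2/2$ if $|p|=1$ or $|\zeta'|=R$. So Lemma~\ref{maxp} gives
$\zeta_1\in Z\cap D$ with $\psi(\zeta_1)=10R$ and $\prod_i|\zeta_1'-y_i|\ge c$. Each
factor is then at least $c(3R)^{-m}$, and therefore $\Phi(\zeta_1)>\lambda$.

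Since $H$ is constant on $Z$, \eqref{sup} and $\psi(\zeta_1)=10R$ give
$E(x(\zeta_1))\le d^{-4+o(1)}$. Put $f_1=f/W(\zeta_1)$. The energy level has the equation
\[
f_1(\zeta)=b(p),\qquad b(p)=\frac{f(0)}{W(\zeta_1)}\Big(1+\frac p{N\sqrt d}\Big)^{-d}.
\]
On $B(\zeta_1,1/R)$ the derivatives of $f_1$ of bounded order are at most $d^{o(1)}$, and
$E$ is comparable to $|b|$ at points of the level. In particular
$|b(p(\zeta_1))|\le d^{-3}$.

\smallskip
2. \emph{A transversal point.} Let $\gamma$ be the trajectory of $X_{f_1}$ through
$\zeta_1$, and write $\pi(\tau)=p(\gamma(\tau)-\zeta_1)=\sum_{j\ge1}a_j\tau^j$. We have
$|a_j|\le M^j$ with $M=d^{o(1)}$. From $\Phi(\zeta_1)>\lambda$ and Lemma~\ref{coupling}
we get $\max_{j\le k}|a_j|\ge c\lambda$.

For $|\tau|\le\lambda^2$ the terms with $j>k$ contribute $o(\lambda|\tau|^k)$ to $\pi$
and to $\tau\pi'$. Any two of the first $k$ terms, unless both vanish, are within a
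factor $100k^2$ of each other only for $\log|\tau|$ in an interval of bounded length.
So there is $s_1\in[c\lambda^2,\lambda^2]$ such that one term dominates both $\pi$ and
$\tau\pi'$ on $|\tau|=s_1$. On this circle $|\pi'|\ge2\lambda_1$, where
$\lambda_1=\lambda^{2k}$, and $\re\pi$ takes values below $-c\lambda^{2k+1}$.

Let $\pi_1$ be a Taylor polynomial of $\pi$, of degree bounded in terms of $n$ and
$\beta$, with $|\pi-\pi_1|\le1/d$ for $|\tau|\le s_1$. Lift the positive real axis by
$\pi_1$, starting at $0$, until the lift reaches the circle. Then follow the circle
until $\re\pi_1=0$. By Crofton's formula this path has length $O(s_1)$, and along it
$\re\pi\ge-1/d$.

Where $\re p(\zeta-\zeta_1)\ge-d^{-1/2}$ in $B(\zeta_1,1/R)$, the fields $X_{f_1-b}$ and
$X_{f_1}$ differ by $|b'|\le Cd^{-5/2}$. By Gronwall's inequality their trajectories stay
within $1/d$ of each other along our path. Since $\pi'=-\partial_qf_1\circ\gamma$, we
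arrive at a point $\zeta_2\in Z$ with
\[
|\zeta_2-\zeta_1|\le\lambda,\qquad|\re p(\zeta_2-\zeta_1)|\le3/d,\qquad
|\partial_qf_1(\zeta_2)|\ge\lambda_1 .
\]

\smallskip
3. \emph{Moving inwards.} Now use $p$ as the parameter on the leaf through $\zeta_2$:
\[
\frac{dq}{dp}=-\frac{\partial_pf_1-b'}{\partial_qf_1},\qquad
\frac{dz}{dp}=-\frac{J\nabla_zf_1}{\partial_qf_1}.
\]
Decrease $\re p$, keeping $\im p$ fixed, until either $|b|=\lambda_1^3$ or $\re p$ has
dropped by $d^{-1/4}$. Along this segment $|b'|\le2\sqrt d\,|b|$, and $\log|b|$ increases
at rate at least $\sqrt d/3$. Hence $\int|b'|\,|dp|\le6\lambda_1^3$. Note that
$d^{-1/4}\le\lambda_1^3$. So, as long as $|\partial_qf_1|\ge\lambda_1/2$, the total
displacement is at most $d^{o(1)}\lambda_1^2$. This changes $\partial_qf_1$ by
$o(\lambda_1)$, and therefore the solution exists on the whole segment.

If $\re p$ dropped by $d^{-1/4}$ we would reach a point of $Z$ with $\psi<0$, which is
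impossible. So we reach $|b|=\lambda_1^3$, where $E\ge c\lambda^{6k}\ge d^{-\beta}$.
\end{proof}

\section{Proof of Theorem~\ref{entire}}

Fix an invertible $\Lambda$. By Proposition~\ref{criterion} it suffices to prove the
following.

\begin{prop}\label{limit}
Almost surely every zero of $G\circ\Lambda$ is trapped.
\end{prop}

We shall build traps on one side of a real hyperplane while hardly changing the function
on the other side.

\begin{lemma}\label{build}
Let $f$ be entire with $df\ne0$ on its zero set, and let $D\subset\{\re q<0\}$ be
compact. Suppose that every leaf meeting $D$ has a point with $\re q>0$. Then for every
$c_0>0$ there is an entire function $\varphi$ of exponential type such that
$|\varphi|\le c_0W^{1/2}$ on $\{\re q\le0\}$ and all zeros of $f+\varphi$ in $D$ are
trapped.
\end{lemma}
\begin{proof}
1. \emph{Tubes.} Let $x\in D$ be a zero. On its leaf $q$ is a non-constant holomorphic
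function, so the component of $\{\re q<0\}$ containing $x$ has a boundary point
$x^*=(p^*,q^*,z^*)$ at which $dq\ne0$ on the leaf. That is, $\kappa=f_p(x^*)\ne0$. Write
$w=p-p^*$ and choose $s_0,s>0$ so that
\[
|f-\kappa w|<|\kappa|s_0/2\qquad\text{for }|w|=s_0,\ |q-q^*|\le2s,\ |z-z^*|\le2s.
\]
For these $(q,z)$ and $0\le\tau\le1$, the function $f^\tau=(1-\tau)f+\tau\kappa w$ has
exactly one zero $P^\tau(q,z)$ with $|w|<s_0$. The gradients $\nabla_zP^\tau$ are
uniformly bounded for $|z-z^*|\le s$. Choose $s_1<s/3$ so small that, for any of these
graphs and even with $\tau$ varying, solutions of \eqref{graph} move by less than $s/2$
along $q$-paths of length $4s_1$.

The leaf joins $x$, inside $\{\re q<0\}$, to a point of the set
\[
\Sigma=\{q=q^*-s_1,\ |z-z^*|<s/2,\ |w|<s_0\}.
\]
This persists for nearby zeros of nearby functions. By compactness, finitely many points
$x^*$ suffice in the following sense. If $\tilde f$ is close enough to $f$ on a certain
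compact subset of $\{\re q<0\}$, then every zero of $\tilde f$ in $D$ lies on a leaf that
meets one of the sets $\Sigma$.

\smallskip
2. \emph{A model.} Choose $\xi_0=0,\xi_1,\dots,\xi_M$ in the $\delta$-ball of
$\mathfrak g$ so that every $\exp\xi$ with $\|\xi\|\le\delta$ is within $\varepsilon/2$
of some $\exp\xi_i$ on $\overline{B_1}$.

For each $x^*$ attach a tree to the half-plane $\{\re q\le0\}$. It consists of a straight
stem of length less than $s_1$, starting on the imaginary axis within $s_1$ of $q^*$,
and $M+1$ straight arms issuing from the end of the stem. Each arm ends on the boundary
of a small closed disc. Take the trees disjoint, with no other contacts. Then the union
$S$ of the half-plane, the trees and the discs has connected complement.

We define a continuous function $\Psi(p,q,z)$ for $q\in S$, entire in $(p,z)$ and
holomorphic for $q$ in the interior of $S$. Put $\rho=4s/\delta$ and let $b$ be a large
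constant.
\begin{itemize}
\item On the half-plane, $\Psi=f$.
\item On the first half of the stem, $\Psi=f^\tau$, with $\tau$ going from $0$ to $1$.
\item On the second half of the stem, $\Psi=\kappa w(1-\tau w/b)$, with $\tau$ going from
$0$ to $1$.
\item On the first half of arm $i$, $\Psi=-(\kappa/b)(w-\chi(q)P_i(z))(w-b)$. Here
$J\nabla P_i(z)=\rho\,\xi_i((z-z^*)/\rho)$, and $\chi$ is continuous, vanishes at both
ends and has $\int\chi\,dq=-1$. We take $b>|\chi P_i|$ for $|z-z^*|\le3\rho$.
\item On the rest of the arm and its disc, $\Psi=-(\kappa/b)((w-b/2)^2-\omega(q))$. Here
$\omega$ starts at $b^2/4$, has no zero on the arm, and equals $q-q_i$ on the disc, whose
centre is $q_i$.
\end{itemize}

Follow the simple roots $p$ of $\Psi$ and solve \eqref{graph}. Starting from $\Sigma$ we
reach the end of the stem on the sheet $w=0$, with $|z-z^*|<s$. Going out along arm $i$
applies the time-one flow of $J\nabla P_i$ to $z$. Going once round the disc exchanges
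the two sheets, and we return on the sheet $w=b$ with $z$ constant. Finally, running the
corresponding path for arm $0$ backwards brings us to the sheet $w=0$ without changing
$z$. These loops therefore realise all the maps $\exp\xi_i$, rescaled to
$\overline{B(z^*,\rho)}$.

Only simple roots over compact sets were used. Suppose that $\tilde f$ is entire and close
enough to $\Psi$ on a large compact subset of $\{q\in S\}$. By Rouch\'e's theorem and
Cauchy's estimates, its roots and their $z$-derivatives are close to those of $\Psi$
along all these paths, and so are the solutions of \eqref{graph}. These solutions lie on
leaves of $\tilde f$. Hence $\tilde f$ has a trap over the end of each stem, with core
over $B(z^*,2s)$, and all its zeros in $D$ are trapped.

\smallskip
3. \emph{Approximation.} Approximate $\Psi-f$ on this compact set by a finite Taylor sum
$\sum_\alpha\phi_\alpha(q)(p,z)^\alpha$. Each $\phi_\alpha$ is continuous on $S$,
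holomorphic in its interior, and zero on the half-plane. Fix a real $a>1+\max_S\re q$.
Mergelyan's theorem, in the variable $1/(a-q)$, approximates $\phi_\alpha$ uniformly on
$S$ by polynomials in that variable. Truncating the integral
\[
(a-q)^{-j}=\frac1{(j-1)!}\int_0^\infty t^{j-1}e^{-t(a-q)}\,dt
\]
approximates these uniformly on $S$ by entire functions $\varphi_\alpha$ of exponential
type. The function $\varphi=\sum_\alpha\varphi_\alpha(q)(p,z)^\alpha$ has the required
properties once the errors are small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{limit}]
Write $g=G\circ\Lambda$. For entire $f$ put
$f_a(\zeta)=f(a+\zeta)e^{-\langle\Lambda\zeta,\Lambda a\rangle}/W(a)$, so that $g_a$ has
the law of $g$. Let $\mathcal A$ be a lattice with covering radius at most $1$.

By Corollary~\ref{flat} and the Borel--Cantelli lemma, almost surely, for all large
dyadic $r$, no $g_a$ with $a\in\mathcal A\cap B_{10r}$ is $(r/100)$-flat. It follows that
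\begin{equation}\label{spread}
\text{every non-empty invariant set $Z$ has }\dist(y,Z)\le|y|/2\text{ for large }|y|.
\end{equation}
Indeed, otherwise a ball centred at $y$, of radius between $|y|/2$ and $2|y|$, would
touch $Z$. In particular every leaf has a point with $\re q>0$.

For $r>0$ let $D_r$ be the closed ball of radius $r/2$ about $y_r=(0,-r,0)$. By
Corollary~\ref{flat} we can fix a large $r_0$ and an event $\Omega$ of positive
probability on which, for all $a\in\mathcal A$ with $|a|\ge r_0/3$, no function within
$(|a|/100)^{-1/2}$ of $g_a$ on $B_5$ is $(|a|/100)$-flat. We choose $c_0$ so small that
\begin{equation}\label{small}
\sup_{\re q\le0}|\varphi|W^{-1/2}<2c_0
\end{equation}
implies $|\varphi_a|\le(|a|/100)^{-1/2}$ on $B_5$ whenever $B(a,5)\subset\{\re q\le0\}$.

Suppose that $\Omega$ holds, that $\varphi$ satisfies \eqref{small}, and that
$g+\varphi$ satisfies \eqref{spread}. Then every leaf closure $Z$ of $g+\varphi$ meets
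$D_{r_0}$. If not, by continuity $\dist(y_r,Z)=r/2$ for some $r>r_0$. Then
$(g+\varphi)_a$ is $(r/26)$-flat for a lattice point $a$ within distance $1$ of $D_r$,
which contradicts the choice of $\Omega$.

Let $\mathcal H$ be the Hilbert space with reproducing kernel
$e^{\langle\Lambda x,\Lambda y\rangle/2}$. It is separable, contains the functions of
exponential type, and lies in the Cameron--Martin space of $g$. Its elements satisfy
$|\varphi|\le\|\varphi\|W^{1/2}$. For almost every $g$, consider the set of
$\varphi\in\mathcal H$ for which \eqref{small} holds and all zeros of $g+\varphi$ in
$D_{r_0}$ are trapped. It is open by the stability property, and non-empty by (G4) and
Lemma~\ref{build}. Using a countable dense subset of $\mathcal H$, we find one fixed
$\varphi$ that belongs to this set on a part of $\Omega$ of positive probability.

By (G3), $g+\varphi$ satisfies \eqref{spread} and (G4) almost surely. So, with positive
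probability, every leaf of $g+\varphi$ accumulates at a trapped point, and all zeros of
$g+\varphi$ are trapped. By (G3) again, the same holds for $g$ with positive probability.
This event is Borel by the stability property, and it is translation invariant. By (G2)
it has probability one.
\end{proof}

\section{Proof of Theorem~\ref{main}}

By Propositions~\ref{wall} and \ref{entry} it remains to trap the leaves that meet $B_2$.
Their energies satisfy $|h|\le3^d$. Every leaf is unbounded, since a bounded trajectory
would be defined for all complex times and hence be constant. So the closure $Z$ of such
a leaf meets the sphere $|x|=5$. Fix a point $y$ of this sphere and a large number $R$.

Take a maximal $d^{-1/2}$-separated set $\mathcal A_d\ni y$ in the shell
$4\le|x|\le6$. In the chart at $a\in\mathcal A_d$, the level $\{H=h\}$ is the zero set of
\[
f-h\,(1+|a|^2)^{-d/2}\Big(1+\frac p{N\sqrt d}\Big)^{-d}.
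\]
The second term is exponentially small on every fixed ball, uniformly for $|h|\le3^d$.
By Lemma~\ref{coupling}, with overwhelming probability all these functions are within
$O(d^{-1/3})$ of $G\circ\Lambda$ on such a ball. Here $G$ and $\Lambda$ depend on $a$ but
not on $h$, and $\Lambda$ ranges over a compact set of invertible maps.

We apply Corollary~\ref{flat} with $A=4n+1$. The set $\mathcal A_d$ has $O(d^{2n})$
points. So, with probability $1-o(1)$, no unit ball centred on the sphere $|x|=5$ touches
any of our sets $Z$. The function $\dist(\cdot,Z)$ on this sphere vanishes somewhere and
omits the value $1$. Hence $\dist(y,Z)<1$.

Now suppose that $r\le\sqrt d\,\dist(y,Z)<2r$, where $r=2^jR\le\sqrt d$ and $j\geq0$. A
ball centred at $y$ touches $Z$, so the defining function is $(r/100)$-flat in the chart
at one of the $O(r^{4n})$ points of $\mathcal A_d\cap B(y,3r/\sqrt d)$. Summing over $j$,
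we find that outside an event of probability $C/R+o(1)$ all our leaves meet
$B(y,R/\sqrt d)$.

Finally consider the chart at $y$, where $\Lambda=\Lambda_{1/5}$. By
Proposition~\ref{limit} and the stability property there is an integer $L$, independent
of $d$, such that the following has probability at least $1-1/R$: for every holomorphic
function within $1/L$ of $G\circ\Lambda$ on $B_L$, all zeros in $\overline{B_R}$ are
trapped. For large $d$ this applies to all the levels with $|h|\le3^d$ at once.

Thus every leaf of every energy is trapped, outside an event of probability $C/R+o(1)$.
Since $R$ is arbitrary, Theorem~\ref{main} follows from Proposition~\ref{criterion}.
\qed

\begin{thebibliography}{HKPV}
\bibitem[Ab]{Ab} R. Abugaliev, \emph{Characteristic foliation on hypersurfaces with
positive Beauville--Bogomolov--Fujiki square}, arXiv:2102.02799.
\bibitem[AH]{AH} F. Anella and D. Huybrechts, \emph{Characteristic foliations -- a
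survey}, arXiv:2201.07624.
\bibitem[BMO]{BMO} J. Buckley, X. Massaneda and J. Ortega-Cerd\`a, \emph{Inhomogenous
random zero sets}, Indiana Univ. Math. J. 63 (2014).
\bibitem[DN]{DN} C. M. Dawson and M. A. Nielsen, \emph{The Solovay--Kitaev algorithm},
Quantum Inf. Comput. 6 (2006).
\bibitem[DK]{DK} D. Dolgopyat and R. Krikorian, \emph{On simultaneous linearization of
diffeomorphisms of the sphere}, Duke Math. J. 136 (2007).
\bibitem[EPR]{EPR} A. Enciso, D. Peralta-Salas and \'A. Romaniega,
\emph{Non-integrability and chaos for natural Hamiltonian systems with a random
potential}, Adv. Math. 437 (2024).
\bibitem[FS]{FS} J. E. Forn{\ae}ss and N. Sibony, \emph{Complex dynamics in higher
dimension}, in Several Complex Variables, MSRI Publ. 37, 1999.
\bibitem[Gh]{Gh} \'E. Ghys, \emph{Sur les groupes engendr\'es par des diff\'eomorphismes
proches de l'identit\'e}, Bol. Soc. Brasil. Mat. 24 (1993).
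\bibitem[HKPV]{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, \emph{Zeros of
Gaussian analytic functions and determinantal point processes}, Amer. Math. Soc., 2009.
\bibitem[HV]{HV} J.-M. Hwang and E. Viehweg, \emph{Characteristic foliation on a
hypersurface of general type in a projective symplectic manifold}, arXiv:0812.2714.
\bibitem[IY]{IY} Yu. Ilyashenko and S. Yakovenko, \emph{Lectures on analytic differential
equations}, Amer. Math. Soc., 2008.
\bibitem[LR]{LR} F. Loray and J. Rebelo, \emph{Minimal, rigid foliations by curves on
$\mathbb{CP}^n$}, J. Eur. Math. Soc. 5 (2003).
\bibitem[MM]{MM} L. Markus and K. R. Meyer, \emph{Generic Hamiltonian dynamical systems
are neither integrable nor ergodic}, Mem. Amer. Math. Soc. 144 (1974).
\bibitem[MR]{MR} J. J. Morales-Ruiz and J.-P. Ramis, \emph{Galoisian obstructions to
integrability of Hamiltonian systems}, Methods Appl. Anal. 8 (2001).
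\bibitem[NS]{NS} F. Nazarov and M. Sodin, \emph{On the number of nodal domains of random
spherical harmonics}, Amer. J. Math. 131 (2009).
\bibitem[SZZ]{SZZ} B. Shiffman, S. Zelditch and S. Zrebiec, \emph{Overcrowding and hole
probabilities for random zeros on complex manifolds}, Indiana Univ. Math. J. 57 (2008).
\bibitem[ST]{ST} M. Sodin and B. Tsirelson, \emph{Random complex zeroes, III. Decay of
the hole probability}, Israel J. Math. 147 (2005).
\bibitem[Zh]{Zh} Z. Zhang, \emph{On stable transitivity of finitely generated groups of
volume preserving diffeomorphisms}, arXiv:1701.05272.
\bibitem[Zi]{Zi} S. L. Ziglin, \emph{Branching of solutions and nonexistence of first
integrals in Hamiltonian mechanics, I}, Funct. Anal. Appl. 16 (1982).
\end{thebibliography}
\end{document}
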